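\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lemma]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\End}{End}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}

\title[Strong property (T) for elementary groups]{Strong property (T) for elementary groups \\ over properly infinite rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

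\begin{abstract}
We prove that for $n\geqslant 3$ the elementary group $\EL_n(R)$ over a finitely generated properly infinite ring of positive characteristic has Lafforgue's strong property (T) with respect to all Banach spaces of nontrivial type.
This answers a question of Chatterji and Kassabov.
The result applies, in particular, to the unit group of the binary Leavitt algebra over a finite field.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
The subject of this paper is strong property (T) for elementary groups over noncommutative rings.
Recall that Kazhdan's property (T) of a group amounts to the existence of a single element of its maximal $C^*$-algebra which projects every unitary representation onto its invariant vectors.
The strengthening introduced by V.~Lafforgue in~\cite{La08, La09} asks for such a projection for all representations of \emph{small exponential growth}, i.\,e. those satisfying $\|\pi(g)\|\leqslant Ce^{\theta\ell(g)}$, where $\ell$ is the word length, $\theta>0$ is small and $C$ is arbitrary.
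This property has applications to fixed points in Banach spaces, to expanders and to actions on hyperbolic graphs.
It is known for higher rank simple groups over local fields and their lattices (see~\cite{La08, La09, Li14, dlS19}) and for cocompact lattices of $\widetilde{\mathsf A}_2$-buildings~\cite{LSW}.
Its version for all Banach spaces of nontrivial type, called \emph{strong Banach property \textup{(T)}}, was proved over non-Archimedean fields in~\cite{La09, Li14} and, recently, for $\SL_3(\mathbb{R})$ and its lattices in~\cite{Yao}.
These proofs rely on harmonic analysis on an ambient locally compact group or on a building.

Another source of Kazhdan groups is the theorem of M.~Ershov and A.~Jaikin-Zapirain~\cite{EJ}, by which $\EL_n(R)$ has property (T) for every finitely generated ring $R$ and $n\geqslant3$.
For polynomial rings over large finite fields I.~Oppenheim~\cite{Op17} obtained a ``robust'' Banach version of this result, in which the constant $C$ is not allowed to be arbitrary.
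In~\cite[Question~7]{CK} I.~Chatterji and M.~Kassabov asked whether $\EL_4(R)$ has strong property (T) under suitable assumptions on the ring $R$.

Our main goal is to answer this question in the affirmative.
A ring $R$ is called \emph{properly infinite} if the right module $R^2$ is isomorphic to a direct summand of $R$.
For example, every simple ring containing an element which is invertible on one side only is properly infinite.
\begin{thm}\label{thm:main}
Let $R$ be a finitely generated ring of positive characteristic and let $n\geqslant 3$.
Suppose that we are in one of the following two situations:
\begin{enumerate}
\item $G=\EL_n(R)$ and $R$ is properly infinite;
\item $G=\St_n(R)$ and $R\cong R^2$ as right $R$-modules.
\end{enumerate}
Then $G$ has strong Banach property \textup{(T)}.
\end{thm}
Precise definitions are given in section~\ref{sec:preliminaries}.
If $R$ is a finitely presented ring and $n\geqslant4$, then the Steinberg group $\St_n(R)$ is finitely presented by~\cite{KM}, so the theorem also provides finitely presented examples.
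Our argument does not cover characteristic zero, and it says nothing about commutative rings such as $\ZZ[x]$.

The proof uses generation by finite subgroups with small mutual angles, a method which is due to J.~Dymara and T.~Januszkiewicz~\cite{DJ} and was developed in~\cite{EJ, Op17}.
A fixed system of finite subgroups can only handle a bounded range of constants $C$.
We construct, for arbitrarily large $m$, five finite subgroups generating $G$ whose angles are exponentially small in $m$, while the lengths of their elements are only \emph{linear} in $m$ (see Proposition~\ref{prop:subgroups}).
This lets us choose $m$ in terms of $C$ without changing $\theta$.

As an application, in section~\ref{sec:applications} we obtain a fixed point theorem for affine actions (see Corollary~\ref{cor:fixed}) and the following result.
\begin{thm}\label{thm:simple}
\begin{enumerate}
\item Let $R$ be a finitely generated purely infinite simple ring of positive characteristic and let $n\geqslant3$.
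Then the quotient of $\EL_n(R)$ by its center is an infinite simple group with strong Banach property \textup{(T)}.
\item For every finite field $F$ the unit group of the Leavitt algebra $L_F(1,2)$ has strong Banach property \textup{(T)}.
\end{enumerate}
\end{thm}

\section{Preliminaries}\label{sec:preliminaries}
All rings are associative and unital, and all Banach spaces are complex.
We set $[g,h]=ghg^{-1}h^{-1}$ and write $\Av$ for the average over a finite set.

A ring $R$ is properly infinite if and only if it contains elements $s_0,s_1,t_0,t_1$ such that
\begin{equation}\label{eq:cohn}
t_0s_0=t_1s_1=1,\qquad t_0s_1=t_1s_0=0.
\end{equation}
One has $R\cong R^2$ if and only if they can be chosen so that, in addition, $s_0t_0+s_1t_1=1$.
The algebra over a field $F$ presented by these five relations is the \emph{Leavitt algebra} $L_F(1,2)$.
The next fact is well known.
\begin{lemma}\label{lemma:infinite}
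If $ts=1$ and $1-st$ generates $R$ as a two-sided ideal, then $R$ is properly infinite.
\end{lemma}
\begin{proof}
Set $f=1-st$, so that $tf=fs=0$, and write $1=\sum_{i=0}^{k-1}a_ifb_i$.
The elements $s_0=\sum s^ifb_i$, $t_0=\sum a_ift^i$, $s_1=s^k$, $t_1=t^k$ satisfy~\eqref{eq:cohn}.
\end{proof}

Denote by $E_{ij}$ the matrix units of $\Mat_n(R)$, $n\geqslant 3$.
The \emph{elementary group} $\EL_n(R)$ is generated by the matrices $x_{ij}(r)=1+rE_{ij}$, $i\neq j$, $r\in R$.
The \emph{Steinberg group} $\St_n(R)$ is given by generators $x_{ij}(r)$ and relations
\begin{gather*}
x_{ij}(r)x_{ij}(r')=x_{ij}(r+r'),\qquad [x_{ij}(r),x_{jk}(r')]=x_{ik}(rr')\quad (i\neq k),\\
[x_{ij}(r),x_{kl}(r')]=1\quad (i\neq l,\ j\neq k).
\end{gather*}
Both groups are finitely generated if $R$ is.
We will often use the following identity, valid in any ring:
\begin{equation}\label{eq:comm}
[1+\alpha,1+\beta]=1+\alpha\beta,\quad\text{provided that}\quad \alpha^2=\beta^2=\beta\alpha=0.
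\end{equation}

By a \emph{class of nontrivial type} we mean the class $\cE$ of all Banach spaces having Rademacher type $\kappa$ with constant at most $\tau$, for some fixed $1<\kappa\leqslant2$ and $\tau\geqslant1$.
The only property of such classes which we need is the following consequence of J.~Bourgain's Hausdorff--Young inequality~\cite{Bo88} (cf.~\cite[\S2]{La09}).
\begin{lemma}\label{lemma:Bourgain}
For every class $\cE$ of nontrivial type there exist $D\geqslant1$ and $\beta>0$ such that for every $V\in\cE$, every finite abelian group $B$ and every function $f\colon B\to V$ one has
\[ \Av_{\psi}\,\bigl\|\Av_{a\in B}\,\psi(a)f(a)\bigr\|\leqslant D|B|^{-\beta}\max_{a\in B}\|f(a)\|, \]
where $\psi$ runs over the characters of $B$.
\end{lemma}

Let $G$ be a finitely generated group with word length $\ell$.
For $\theta>0$ and $C\geqslant1$ denote by $\cA(G,\cE,\theta,C)$ the completion of $\mathbb{C}[G]$ with respect to the norm $\|f\|=\sup_\pi\|\pi(f)\|$, where $\pi$ runs over the representations of $G$ on spaces from $\cE$ such that $\|\pi(g)\|\leqslant Ce^{\theta\ell(g)}$ for all $g\in G$.
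We regard finitely supported probability measures on $G$ as elements of $\mathbb{C}[G]$ and call them simply \emph{measures}.
\begin{dfn}[cf.~\cite{La08, La09, dlS19}]\label{dfn:strongT}
The group $G$ has \emph{strong Banach property \textup{(T)}} if for every class $\cE$ of nontrivial type there exists $\theta>0$ such that for every $C\geqslant1$ the algebra $\cA(G,\cE,\theta,C)$ contains an element $P$ which is a limit of symmetric measures and satisfies $gP=Pg=P$ for all $g\in G$.
\end{dfn}
In this case $\pi(P)$ is a projection onto the space of invariant vectors for every $\pi$ as above.
\emph{Strong property \textup{(T)}} is the special case in which only Hilbert spaces are considered.
Lafforgue's definition refers to all length functions on $G$, but each of them is dominated by a multiple of $\ell$.
Both properties pass to quotient groups.

\section{Averaging operators}\label{sec:averaging}
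In this section we reduce the construction of $P$ to the search for suitable finite subgroups.
We begin with an estimate for pairs of subgroups whose commutator map is built from scalar products over a finite ring.
Then, in section~\ref{sec:criterion}, we show that such estimates force certain products of averaging operators to converge.
For a finite subgroup $H\leqslant G$ we set $P_H=\Av_{h\in H}\,h\in\mathbb{C}[G]$.

\subsection{Heisenberg pairs}
Fix a finite commutative ring $\cO$ and natural numbers $N$, $K$.
For columns $a,b\in\cO^N$ set $a\cdot b=\sum a_\mu b_\mu$.
\begin{dfn}\label{dfn:pair}
Let $X$, $Y$ be finite subgroups of $G$ such that $Z=[X,Y]$ centralizes $X$ and $Y$.
A \emph{chart} is a triple of homomorphisms $x\colon\cO^N\to X$, $y\colon\cO^N\to Y$, $z\colon\cO\to Z$ such that
\[ [x(a),y(b)]=z(a\cdot b),\qquad a,b\in\cO^N. \]
We call $(X,Y)$ a \emph{Heisenberg pair of type $(\cO,N,K)$} if $Z$ is generated by the subgroups $z(\cO)$ of at most $K$ charts.
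\end{dfn}
This condition is symmetric in $X$ and $Y$, and it holds trivially if $X$ and $Y$ commute.
For a Heisenberg pair the group $\langle X,Y\rangle=XYZ$ is finite, and every element of $Z$ is a product of at most $4K$ elements of $X\cup Y$.
The use of the Fourier transform in the next lemma is borrowed from~\cite{La09}.
\begin{lemma}\label{lemma:angle}
Assume that every nonzero quotient ring of $\cO$ has at least $Q$ elements.
Let $(X,Y)$ be a Heisenberg pair of type $(\cO,N,K)$ and let $\pi$ be a representation of $\langle X,Y\rangle$ on $V\in\cE$ by operators of norm at most $\Lambda$.
Then, with $D$ and $\beta$ as in Lemma~\ref{lemma:Bourgain},
\[ \bigl\|\pi\bigl(P_XP_Y(1-P_Z)\bigr)\bigr\|\leqslant KD\Lambda^6\,|\cO|\,Q^{-\beta N}. \]
\end{lemma}
\begin{proof}
We omit $\pi$ from the notation.
First consider a single chart and denote by $P_x$, $P_y$, $P_z$ the averages over the images of $x$, $y$, $z$.
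For $\xi\in V$ one has $(1-P_z)\xi=\sum_{\chi\neq1}\xi_\chi$, where $\chi$ runs over the nontrivial additive characters of $\cO$ and $\xi_\chi=\Av_{c\in\cO}\,\overline{\chi(c)}z(c)\xi$.
Since $z(c)\xi_\chi=\chi(c)\xi_\chi$, we get
\[ P_xP_y\xi_\chi=\Av_b\,y(b)\,\Av_a\,\chi(a\cdot b)x(a)\xi_\chi. \]
Let $I\neq\cO$ be the largest ideal contained in the kernel of $\chi$ and set $B=(\cO/I)^N$.
Then $\chi(a\cdot b)$ induces a perfect pairing on $B$, and $|B|\geqslant Q^N$.
Apply Lemma~\ref{lemma:Bourgain} to the function which sends a coset in $B$ to the average of $x(a)\xi_\chi$ over this coset.
As $\|\xi_\chi\|\leqslant\Lambda\|\xi\|$, we obtain $\|P_xP_y\xi_\chi\|\leqslant D\Lambda^3Q^{-\beta N}\|\xi\|$, whence
\[ \|P_xP_y(1-P_z)\|\leqslant D\Lambda^3|\cO|Q^{-\beta N}. \]

Now let $(x_k,y_k,z_k)$ be the charts from Definition~\ref{dfn:pair} and denote by $Z_k$ the subgroup generated by $z_j(\cO)$, $j<k$.
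Then $1-P_Z=\sum_k(1-P_{z_k})P_{Z_k}$, and the lemma follows from the identity
\[ P_XP_Y(1-P_Z)=\sum\nolimits_k P_X\cdot P_{x_k}P_{y_k}(1-P_{z_k})\cdot P_YP_{Z_k}. \qedhere \]
\end{proof}

\subsection{Convergence of products of averages}\label{sec:criterion}
The following proposition is a variant of the angle criteria of~\cite{DJ, EJ, Op17}.
It differs from them in that one of the pairs is not assumed to have a small angle.
\begin{prop}\label{prop:criterion}
Let $\cA$ be a unital Banach algebra equipped with a homomorphism $G\to\cA^*$, and let $\Lambda\geqslant2$, $\varepsilon>0$ satisfy $10^6K\Lambda^{22}\varepsilon\leqslant1$.
Assume that $G$ is generated by finite subgroups $H_1,\ldots,H_5$ such that $[H_4,H_5]\leqslant\langle H_1,H_2,H_3\rangle$.
Assume further that each pair $(X,Y)=(H_i,H_j)$ with $i\neq j$, $\{i,j\}\neq\{4,5\}$ is a Heisenberg pair of type $(\cO,N,K)$ satisfying
\[ \max_{g\in\langle X,Y\rangle}\|g\|\leqslant\Lambda,\qquad \|P_XP_Y(1-P_{[X,Y]})\|\leqslant\varepsilon. \]
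Then there exists a limit of symmetric measures $P\in\cA$ such that $gP=Pg=P$ for all $g\in G$.
\end{prop}
\begin{proof}
Set $L=3\Lambda^2$ and $\eta=8K\Lambda^2\varepsilon$, so that $L\geqslant12$ and $2L^{10}\eta\leqslant1$.
For $\xi\in\cA$ and a finite subgroup $H$ set $\delta_H(\xi)=\max_{h\in H}\|(h-1)\xi\|$, and notice that $\|(1-P_H)\xi\|\leqslant\delta_H(\xi)$.
We write $P_i$, $\delta_i$ for $P_{H_i}$, $\delta_{H_i}$ and set
\[ \delta=\max(\delta_1,\delta_2,\delta_3),\qquad \delta'=\max(\delta_1,\ldots,\delta_5). \]

Let $(X,Y)$ be one of the Heisenberg pairs and let $Z=[X,Y]$.
Writing an element of $Z$ as a product of $4K$ elements of $X\cup Y$, we see that $\delta_Z\leqslant4K\Lambda\max(\delta_X,\delta_Y)$.
Since $P_YP_XP_Z=P_XP_YP_Z$, for $x\in X$ one has
\[ (x-1)P_Y\xi=(x-1)P_Y\cdot(1-P_X)\xi+(x-1)\cdot P_YP_X(1-P_Z)\cdot(1-P_Z)\xi. \]
Therefore
\begin{equation}\label{eq:step}
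\delta_i(P_j\xi)\leqslant2\Lambda^2\delta_i(\xi)+\eta\max\bigl(\delta_i(\xi),\delta_j(\xi)\bigr)\quad\text{for } \{i,j\}\neq\{4,5\}.
\end{equation}
Moreover, $\delta_i(P_i\xi)=0$ for all $i$.

We first treat the subgroup $\Gamma=\langle H_1,H_2,H_3\rangle$.
By~\eqref{eq:step} one has $\delta(P_j\xi)\leqslant L\delta(\xi)$ for $j\leqslant3$.
For $T=P_3P_2P_1$ the same inequality gives
\[ \delta_1(T\xi)\leqslant2\eta L^2\delta(\xi),\qquad \delta_2(T\xi)\leqslant\eta L^2\delta(\xi),\qquad \delta_3(T\xi)=0. \]
Thus $\delta(T\xi)\leqslant\delta(\xi)/2$, while $\|T\xi-\xi\|\leqslant(1+L+L^2)\delta(\xi)$.
It follows that the powers of $T$ converge to an element $\Pi$ such that
\begin{equation}\label{eq:Pi}
g\Pi=\Pi\ \text{ for } g\in\Gamma,\qquad \|\Pi\xi-\xi\|\leqslant L^3\delta(\xi)\ \text{ for } \xi\in\cA.
\end{equation}

Now set $T'=P_5P_4\Pi$, $\xi_3=\Pi\xi$ and $\xi_4=P_4\xi_3$.
From~\eqref{eq:step}, \eqref{eq:Pi} and the obvious inequality $\delta'(\xi')\leqslant\delta'(\xi)+2\Lambda\|\xi'-\xi\|$ we obtain successively
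\[ \delta'(\xi_3)\leqslant L^4\delta'(\xi),\quad \delta'(\xi_4)\leqslant L^5\delta'(\xi),\quad \delta(\xi_4)\leqslant\eta L^4\delta'(\xi),\quad \delta(T'\xi)\leqslant2\eta L^5\delta'(\xi). \]
To estimate $\delta_4(T'\xi)$, take $g\in H_4$ and $h\in H_5$.
The element $u=h^{-1}ghg^{-1}$ lies in $\Gamma$ and has norm at most $\Lambda^4$.
Since $g\xi_4=\xi_4$, one has
\[ (g-1)h\xi_4=h(u-1)\xi_4=h(u-1)(\xi_4-\Pi\xi_4). \]
Averaging over $h$, we get $\delta_4(T'\xi)\leqslant2\Lambda^5L^3\delta(\xi_4)\leqslant\eta L^{10}\delta'(\xi)$.
Altogether, $\delta'(T'\xi)\leqslant\delta'(\xi)/2$ and $\|T'\xi-\xi\|\leqslant L^6\delta'(\xi)$.
Hence the powers of $T'$ converge to a limit of measures $P$ with $\delta'(P)=0$, i.\,e. with $gP=P$ for all $g\in G$.

Finally, the hypotheses also hold for the homomorphism $g\mapsto(g,g^{-1})$ into the algebra $\cA\times\cA^{\mathrm{op}}$ with the maximum norm.
Applying the above to it, we find measures $\mu_k$ converging in $\cA$ to some $P$, whose images $\check\mu_k$ under inversion converge to some $P'$, such that $gP=P$ and $P'g=P'$ for all $g\in G$.
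Then $P=P'P=P'$, so $P$ is the limit of $(\mu_k+\check\mu_k)/2$ and is invariant on both sides.
\end{proof}

\section{Finite subgroups of elementary groups}\label{sec:subgroups}
In this section $G$ and $R$ are as in Theorem~\ref{thm:main}, and $d\geqslant2$ is an integer such that $dR=0$.
We fix elements satisfying~\eqref{eq:cohn}, with $s_0t_0+s_1t_1=1$ if $G=\St_n(R)$, and a finite generating set $\Omega\ni1$ of the ring $R$.
Set
\[ s=s_1,\qquad t=t_1,\qquad v_i=s^is_0,\qquad w_i=t_0t^i\qquad(i\geqslant0). \]
Then $w_iv_i=1$ and $w_iv_j=0$ for $i\neq j$.
Consequently, the assignment
\[ \varphi\mapsto\widehat\varphi=\sum\nolimits_{i,j\geqslant0}\varphi_{ij}v_iw_j\in R \]
respects sums and products of finite rectangular matrices over $\ZZ/d$.

\subsection{Word length of root unipotents}
Define the \emph{size} of $r\in R$ by $|r|=\max_{i\neq j}\ell(x_{ij}(r))$.
The Steinberg relations imply that
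\begin{equation}\label{eq:size}
|r+r'|\leqslant|r|+|r'|,\qquad |rr'|\leqslant2|r|+2|r'|.
\end{equation}
We can afford only a bounded number of applications of the second inequality.
Long sums will be handled by a form of Horner's rule (cf.~\cite{KR} for similar constructions in $\SL_n(\ZZ)$).
\begin{lemma}\label{lemma:Horner}
There exists a constant $c_0$ such that for all $r_0,\ldots,r_h\in R$ and all integers $0\leqslant a_0\leqslant\ldots\leqslant a_h$, $0\leqslant b_0\leqslant\ldots\leqslant b_h$ one has
\[ \Bigl|\sum\nolimits_i s^{a_i}r_it^{b_i}\Bigr|\leqslant\sum\nolimits_i|r_i|+c_0(a_h+b_h). \]
\end{lemma}
\begin{proof}
The upper left corner of the matrix of $u=x_{12}(s)x_{21}(-t)x_{12}(s)$ equals $\left(\begin{smallmatrix}1-st&s\\-t&0\end{smallmatrix}\right)$.
Hence, both in $\EL_n(R)$ and in $\St_n(R)$,
\[ ux_{23}(r)u^{-1}=x_{13}(sr),\qquad u^{-1}x_{32}(r)u=x_{31}(-rt). \]
Any $x_{ij}(r)$ can be conjugated to any $x_{kl}(\pm r)$ by an element of a fixed finite set.
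Therefore $|sr|\leqslant|r|+c_0$ and $|rt|\leqslant|r|+c_0$ for some constant $c_0$.
It remains to argue by induction on $h$, writing the sum as $s^{a_0}\bigl(r_0+\sum_{i\geqslant1}s^{a_i-a_0}r_it^{b_i-b_0}\bigr)t^{b_0}$.
\end{proof}
Notice that the lemma applies to sums $\sum v_{a_i}r_iw_{b_i}$ as well, since $v_arw_b=s^a(s_0rt_0)t^b$.

\subsection{Cyclotomic subrings}
Fix an odd prime $p$ not dividing $d$ and a primitive root $\gamma$ modulo $p^2$, $1<\gamma<p^2$.
Recall that $\gamma$ is then a primitive root modulo every power of $p$.
For $k\geqslant1$ set
\[ h=p^{k-1},\qquad m=(p-1)h,\qquad \cO_m=(\ZZ/d)[\zeta]\big/\bigl(1+\zeta^h+\ldots+\zeta^{(p-1)h}\bigr). \]
Thus $\cO_m$ is the reduction modulo $d$ of the ring of integers of the $p^k$-th cyclotomic field.
It is a free $\ZZ/d$-module with basis $1,\zeta,\ldots,\zeta^{m-1}$.
Denote by $\sigma$ its automorphism $\zeta\mapsto\zeta^\gamma$.
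\begin{lemma}\label{lemma:cyclotomic}
\begin{enumerate}
\item Every nonzero quotient ring of $\cO_m$ has at least $2^{m/d^p}$ elements.
\item Every additive endomorphism of $\cO_m$ has the form $\sum_{j<m}\alpha_j\sigma^j$ with $\alpha_j\in\cO_m$.
\end{enumerate}
\end{lemma}
\begin{proof}
A residue field of $\cO_m$ has $q^f$ elements, where $q$ is a prime divisor of $d$ and $p^k$ divides $q^f-1$.
Let $p^a<d^p$ be the exact power of $p$ dividing $q^{p-1}-1$.
Since $p$ is odd, the $p$-adic valuation of $q^{(p-1)f}-1$ exceeds that of $f$ by $a$.
Hence $f\geqslant p^{k-a}\geqslant m/d^p$, which proves the first assertion.

For the second one we have to solve a linear system with the Vandermonde matrix $(\sigma^j(\zeta)^i)_{i,j<m}$.
This matrix is invertible, because the difference of two distinct $p^k$-th roots of unity divides $p$.
\end{proof}

Now fix $N\geqslant1$ and set $M=mN$.
In the sequel the constants implied by $O(m)$ may depend on all the data fixed so far, including $N$, but not on $m$.
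Denote by $\one_0,\ldots,\one_{N-1}$ the standard basis of $\cO_m^N$ and identify $\cO_m^N$ with $(\ZZ/d)^M$, giving the number $\mu m+i$ to the basis vector $\zeta^i\one_\mu$.
In this way every $g\in\Mat_N(\cO_m)$ yields an element $\widehat g\in R$, and the coordinatewise action of $\sigma$ yields an element $\widehat\sigma\in R$.
For $r\in R$ set $\widetilde r=\sum_{i<M}v_irw_i$.
Finally, set
\[ e=\widetilde1,\qquad A=\{\widehat g\mid g\in\Mat_N(\cO_m)\},\qquad U=\{\widehat\sigma\}\cup\{\widetilde r\mid r\in\Omega\},\qquad W=\sum_{u\in U}Au. \]
Clearly, $e$ is an idempotent and $W$ is a finite additive subgroup of $eRe$ containing $e$.
One has
\begin{equation}\label{eq:normalize}
\widetilde r\,\widehat g=\widehat g\,\widetilde r,\qquad \widehat\sigma\,\widehat g=\widehat{\sigma(g)}\,\widehat\sigma.
\end{equation}
\begin{lemma}\label{lemma:W}
The set $W$ generates the ring $eRe$, and its elements have size $O(m)$.
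\end{lemma}
\begin{proof}
By Lemma~\ref{lemma:cyclotomic}(2) the subring generated by $W$ contains $v_iw_j$ for $i,j<M$.
It also contains $\widetilde r$ for every $r\in R$, since $r\mapsto\widetilde r$ is a ring homomorphism.
So it contains the elements $v_irw_j$, $i,j<M$, which additively generate $eRe$.

Let $\rho$ be the matrix, in the monomial bases, of the map which reduces polynomials in $\zeta$ of degree less than $p^2m$ to elements of $\cO_m$.
The defining polynomial of $\cO_m$ is a polynomial in $\zeta^h$, therefore
\[ \widehat\rho=\sum_{a'<p-1}\ \sum_{a<p^2(p-1)}c_{a'a}\sum_{b<h}v_{a'h+b}\,w_{ah+b} \]
for some $c_{a'a}\in\ZZ/d$.
The number of pairs $(a',a)$ is bounded, so $|\widehat\rho\,|=O(m)$ by Lemma~\ref{lemma:Horner}.
The $m\times m$ matrices of multiplication by $\sum_{i<m}\alpha_i\zeta^i$ and of $\sigma$ on $\cO_m$ are mapped, respectively, to
\[ \widehat\rho\cdot\Bigl(\sum_{i<m}\alpha_is^i\Bigr)\cdot\Bigl(\sum_{j<m}v_jw_j\Bigr)\qquad\text{and}\qquad \widehat\rho\cdot\sum_{j<m}v_{\gamma j}w_j. \]
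By Lemma~\ref{lemma:Horner} and~\eqref{eq:size} these elements have size $O(m)$.
Placing an $m\times m$ block at the position $(\mu,\nu)$ amounts to multiplying by $s^{\mu m}$ on the left and by $t^{\nu m}$ on the right.
Hence $\widehat\sigma$ and the elements of $A$ have size $O(m)$.
The same is true for $\widetilde r$, $r\in\Omega$, again by Lemma~\ref{lemma:Horner}, and it remains to apply~\eqref{eq:size}.
\end{proof}

We also need to represent columns and rows by elements of $R$.
Let $\lambda\colon\cO_m\to\ZZ/d$ be the coefficient of $\zeta^{m-1}$.
The form $\lambda(a\cdot b)$ on $\cO_m^N$ is perfect, since the matrix $(\lambda(\zeta^{i+j}))_{i,j<m}$ has ones on the antidiagonal and zeroes above it.
For $a,b\in\cO_m^N$ set
\[ v(b)=\sum_{i<M}b_{(i)}v_i,\qquad w(a)=\sum_{i<M}a^{(i)}w_i, \]
where $b_{(i)}\in\ZZ/d$ are the coordinates of $b$, and $a^{(i)}\in\ZZ/d$ are determined by the identity $\lambda(a\cdot b)=\sum a^{(i)}b_{(i)}$.
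These elements have size $O(m)$ by Lemma~\ref{lemma:Horner}, and they satisfy
\begin{equation}\label{eq:vw}
\begin{aligned}
\widehat g\,v(b)&=v(gb), &\qquad \widetilde r\,v(b)&=v(b)r, &\qquad \widehat\sigma\,v(\cO_m^N)&=v(\cO_m^N),\\
w(a)\,\widehat g&=w(g^\top a), & w(a)\,\widetilde r&=rw(a), & w(\cO_m^N)\,\widehat\sigma&=w(\cO_m^N).
\end{aligned}
\end{equation}

\subsection{Generation by five finite subgroups}
Set $K=nN^2(|\Omega|+1)^2$.
\begin{prop}\label{prop:subgroups}
There exists $c>0$ such that for every $m=(p-1)p^{k-1}$ the group $G$ is generated by finite subgroups $H_1,\ldots,H_5$ with the following properties:
\begin{enumerate}
\item $[H_4,H_5]\leqslant\langle H_1,H_2,H_3\rangle$;
\item for $i\neq j$, $\{i,j\}\neq\{4,5\}$, the pair $(H_i,H_j)$ is a Heisenberg pair of type $(\cO_m,N,K)$, and all elements of $\langle H_i,H_j\rangle$ have length at most $cm$.
\end{enumerate}
\end{prop}
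The proof is split into three lemmas, in which we assume that $G=\EL_n(R)$.
Set $f_j=1-e$ for $j\leqslant3$ and $f_j=1$ for $3<j\leqslant n$.
The identity matrix is the sum of the orthogonal idempotents
\[ e_1=eE_{11},\qquad e_2=eE_{22},\qquad e_3=eE_{33},\qquad e_0=\sum\nolimits_{j}f_jE_{jj}. \]
For distinct $i,j\in\{0,1,2,3\}$ consider the abelian group $X_{ij}=1+e_i\Mat_n(R)e_j$.
The groups $X_{ij}$ and $X_{kl}$ commute if $j\neq k$, $i\neq l$.
For distinct $i,j,k$ the commutators of elements of $X_{ij}$ and $X_{jk}$ are given by~\eqref{eq:comm} and lie in $X_{ik}$.
Now define
\begin{gather*}
H_1=x_{12}(W)\leqslant X_{12},\qquad H_2=x_{23}(W)\leqslant X_{23},\qquad H_3=x_{31}(W)\leqslant X_{31},\\
H_4=\Bigl\{1+\sum_{j=1}^nv(b_j)f_jE_{1j}\ \Big|\ b_j\in\cO_m^N\Bigr\}\leqslant X_{10},\\
H_5=\Bigl\{1+\sum_{j=1}^nf_jw(a_j)E_{j2}\ \Big|\ a_j\in\cO_m^N\Bigr\}\leqslant X_{02}.
\end{gather*}
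\begin{lemma}\label{lemma:length}
The groups $H_1,\ldots,H_5$ are contained in $G$, and their elements have length $O(m)$.
\end{lemma}
\begin{proof}
For the first three groups this follows from Lemma~\ref{lemma:W}.
An element of $H_4$ (resp. $H_5$) is the product of the $n$ matrices $1+v(b_j)f_jE_{1j}$ (resp. $1+f_jw(a_j)E_{j2}$).
All of them but one are elementary matrices with parameters of size $O(m)$.
By~\eqref{eq:comm} the remaining one is a commutator of two such matrices:
\begin{align*}
1+v(b)(1-e)E_{11}&=\bigl[x_{12}(v(b)(1-e)),\,x_{21}(1-e)\bigr],\\
1+(1-e)w(a)E_{22}&=\bigl[x_{21}(1-e),\,x_{12}((1-e)w(a))\bigr].\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lemma:generation}
The groups $H_1,\ldots,H_5$ generate $G$, and $[H_4,H_5]\leqslant\Gamma=\langle H_1,H_2,H_3\rangle$.
\end{lemma}
\begin{proof}
Taking commutators with $x_{12}(e)$, $x_{23}(e)$, $x_{31}(e)$, we see that $x_{ij}(W)\leqslant\Gamma$ for all distinct $i,j\in\{1,2,3\}$.
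The elements $r\in eRe$ such that $x_{ij}(r)\in\Gamma$ for all these $i,j$ form a subring, which coincides with $eRe$ by Lemma~\ref{lemma:W}.
Thus $X_{ij}\leqslant\Gamma$ for $i,j\neq0$ and, in particular, $[H_4,H_5]\leqslant X_{12}\leqslant\Gamma$.

Denote by $G'$ the subgroup generated by all $H_i$.
Every $y\in eR$ can be written as $yw_0\cdot v_0$ with $yw_0\in eRe$.
Hence for $i=2,3$ and every $j$ one has
\[ 1+yf_jE_{ij}=[x_{i1}(yw_0),\,1+v_0f_jE_{1j}]\in G'. \]
So $G'$ contains $X_{20}$, $X_{30}$ and $X_{10}=[x_{12}(e),X_{20}]$.
In the same way, writing $y\in Re$ as $w_0\cdot v_0y$ and using $H_5$, we get $X_{01},X_{02},X_{03}\leqslant G'$.

Now let $r\in R$ and $1\leqslant k\neq l\leqslant n$.
The matrix $x_{kl}(r)$ is the product of the matrices $1+e_i\,rE_{kl}\,e_j$, $0\leqslant i,j\leqslant3$.
Those with $i\neq j$ lie in $G'$, and those with $i=j\neq0$ are trivial.
Finally, $e_0\,rE_{kl}\,e_0=\alpha\beta$ for $\alpha=f_krw_0E_{k1}$ and $\beta=v_0f_lE_{1l}$.
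Since $1+\alpha\in X_{01}$, $1+\beta\in X_{10}$ and $\beta\alpha=0$, the last factor lies in $G'$ by~\eqref{eq:comm}.
\end{proof}

\begin{lemma}\label{lemma:pairs}
For $i\neq j$, $\{i,j\}\neq\{4,5\}$, the pair $(H_i,H_j)$ is a Heisenberg pair of type $(\cO_m,N,K)$.
\end{lemma}
\begin{proof}
The group $H_4$ commutes with $H_1$, $H_2$, and the group $H_5$ commutes with $H_1$, $H_3$.
Each of the five remaining pairs lies in some $(X_{ij},X_{jk})$ with distinct $i,j,k$, so its commutator subgroup $Z\leqslant X_{ik}$ centralizes it.
It remains to exhibit the charts.

\textsc{Case $(H_1,H_2)$.}
By~\eqref{eq:normalize} one has $Z\leqslant x_{13}\bigl(\sum_{u,u'\in U}Auu'\bigr)$.
For $u,u'\in U$ and $\mu,\nu<N$ set
\[ x(a)=x_{12}\bigl(\widehat{\one_\mu a^\top}\,u\bigr),\qquad y(b)=x_{23}\bigl(\widehat{b'\one_\nu^\top}\,u'\bigr),\qquad z(\alpha)=x_{13}\bigl(\widehat{\alpha\one_\mu\one_\nu^\top}\,uu'\bigr), \]
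where $b'=\sigma^{-1}(b)$ if $u=\widehat\sigma$ and $b'=b$ otherwise.
By~\eqref{eq:normalize} these are charts, and the corresponding subgroups $z(\cO_m)$ generate $Z$.
The pairs $(H_2,H_3)$ and $(H_3,H_1)$ differ from this one by a permutation of indices.

\textsc{Case $(H_3,H_4)$.}
For $r\in\Omega$, $\mu<N$ and $1\leqslant j\leqslant n$ set
\[ x(a)=x_{31}\bigl(\widehat{\one_\mu a^\top}\,\widetilde r\,\bigr),\qquad y(b)=1+v(b)f_jE_{1j},\qquad z(\alpha)=1+v(\alpha\one_\mu)rf_jE_{3j}. \]
These are charts by~\eqref{eq:comm} and~\eqref{eq:vw}.
Since $1\in\Omega$, formulae~\eqref{eq:vw} also give $W\cdot v(\cO_m^N)\subseteq\sum_{r\in\Omega}v(\cO_m^N)r$, so the subgroups $z(\cO_m)$ generate $Z$.

\textsc{Case $(H_5,H_2)$.}
The argument of the previous case applies to the charts
\[ x(a)=1+f_jw(a)E_{j2},\qquad y(b)=x_{23}\bigl(\widehat{b\one_\mu^\top}\,\widetilde r\,\bigr),\qquad z(\alpha)=1+f_jrw(\alpha\one_\mu)E_{j3}. \]
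In each case the number of charts does not exceed $K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:subgroups}]
\textsc{Case $G=\EL_n(R)$.}
For a Heisenberg pair $(X,Y)$ every element of $\langle X,Y\rangle$ is a product of at most $4K+2$ elements of $X\cup Y$.
So the assertion follows from the three lemmas above.

\textsc{Case $G=\St_n(R)$.}
Here we can arrange that $e=1$.
Indeed, the elements
\[ \omega=\sum_{i<M-1}v_iw_i+s^{M-1}w_{M-1},\qquad \omega'=\sum_{i<M-1}v_iw_i+v_{M-1}t^{M-1} \]
have size $O(m)$ by Lemma~\ref{lemma:Horner} and satisfy $\omega'\omega=e$.
Since now $v_iw_i=s^it^i-s^{i+1}t^{i+1}$, they also satisfy $\omega\omega'=1$.
Replace $v(b)$ and $w(a)$ with $\omega v(b)$ and $w(a)\omega'$, and replace $\widehat g$, $\widehat\sigma$, $\widetilde r$ with their images under the ring isomorphism $eRe\to R$, $r\mapsto\omega r\omega'$.
This preserves the relations~\eqref{eq:normalize}, \eqref{eq:vw} and the estimates of size, and it does not change $v_0$, $w_0$.

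We now have $f_1=f_2=f_3=0$.
Thus $H_4$ and $H_5$ are products of subgroups of $x_{1j}(R)$ and $x_{j2}(R)$, respectively, with $j>3$, and all five groups can be defined in $\St_n(R)$.
Any two of them lie in a subgroup which is upper unitriangular for some ordering of the indices, and such a subgroup of $\St_n(R)$ maps injectively to $\EL_n(R)$.
Therefore Lemma~\ref{lemma:pairs} remains valid.
So do Lemmas~\ref{lemma:length} and~\ref{lemma:generation}, whose proofs for $e=1$ use only the Steinberg relations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cE$ be a class of nontrivial type and let $D$, $\beta$ be given by Lemma~\ref{lemma:Bourgain}.
Choose $N$ so large that $d\cdot2^{-\beta N/d^p}\leqslant1/4$.
Let $K$ and $c$ be the constants of Proposition~\ref{prop:subgroups} for this $N$ and set
\[ \theta=\frac{\log2}{28c}. \]
Now take an arbitrary $C\geqslant1$ and consider the subgroups $H_1,\ldots,H_5$ corresponding to some $m$.
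For $\{i,j\}\neq\{4,5\}$ the norms in $\cA(G,\cE,\theta,C)$ of the elements of $\langle H_i,H_j\rangle$ do not exceed
\[ \Lambda=2Ce^{\theta cm}=2C\cdot2^{m/28}. \]
Since $|\cO_m|=d^m$, Lemmas~\ref{lemma:angle} and~\ref{lemma:cyclotomic}(1) show that in Proposition~\ref{prop:criterion} one can take $\varepsilon=KD\Lambda^64^{-m}$.
Then
\[ 10^6K\Lambda^{22}\varepsilon=10^6K^2D(2C)^{28}\cdot2^{-m}, \]
which is less than $1$ for large $m$.
For such $m$ Proposition~\ref{prop:criterion} provides the required element $P$.
\end{proof}

\section{Applications}\label{sec:applications}
\subsection{Fixed points of affine actions}
The following consequence of strong property (T) is standard (cf.~\cite{La09}).
\begin{cor}\label{cor:fixed}
Let $G$ be as in Theorem~\ref{thm:main} and let $V$ be a Banach space of nontrivial type.
There exists $\theta_0>0$ such that every affine action of $G$ on $V$ whose linear part satisfies $\sup_ge^{-\theta_0\ell(g)}\|\pi(g)\|<\infty$ has a fixed point.
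\end{cor}
\begin{proof}
Let $\theta$ correspond to a class of nontrivial type containing $V\oplus\mathbb{C}$ and set $\theta_0=\theta/2$.
Extend the action on the hyperplane $V\times\{1\}$ to a linear representation of $G$ on $V\oplus\mathbb{C}$.
In this representation the norm of $g$ is $O\bigl((1+\ell(g))e^{\theta_0\ell(g)}\bigr)$, hence it is at most $Ce^{\theta\ell(g)}$ for some $C$.
Being a limit of measures, $P$ preserves the hyperplane, so $P\cdot(0,1)$ is a fixed point.
\end{proof}
The assumption on the type cannot be omitted, since an infinite group $G$ has no fixed points in the affine hyperplane of $\ell^1(G)$ formed by the functions with sum $1$.

\subsection{Simple groups and Leavitt algebras}
Recall that a ring $R\neq0$ is \emph{purely infinite simple} if it is not a division ring and for every $r\neq0$ there exist $a,b\in R$ with $arb=1$, see~\cite{AGP}.
\begin{proof}[Proof of Theorem~\ref{thm:simple}]
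Applying the definition to a nonzero noninvertible $r$, we see that $R$ contains an element which is invertible on one side only.
By Lemma~\ref{lemma:infinite} the ring $R$ is properly infinite, so $\EL_n(R)$ and its quotients have strong Banach property (T).
Further, $R$ is an exchange ring by~\cite{Ara}.
For a simple exchange ring the classification theorem of~\cite{Pr} asserts that a subgroup of $\GL_n(R)$, $n\geqslant3$, normalized by $\EL_n(R)$ is either central or contains $\EL_n(R)$.
Hence the quotient of $\EL_n(R)$ by its center is simple.
It is infinite, since $x_{12}(R)$ embeds in it.

The algebra $R=L_F(1,2)$ is purely infinite simple and isomorphic to $\Mat_3(R)$, and for finite $F$ it is a finitely generated ring.
By~\cite[\S2]{AGP} the group $\GL_3(R)$ is generated by elementary and diagonal matrices, and $\mathrm{K}_1(R)$ is the abelianization of $R^*$.
On the other hand, $\mathrm{K}_1(R)=0$ by~\cite{ABC}.
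Thus $R^*$ is perfect, and the Whitehead lemma shows that all diagonal matrices lie in $\EL_3(R)$.
We conclude that $R^*\cong\GL_3(R)=\EL_3(R)$, so the second assertion also follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ara} P.~Ara, \emph{The exchange property for purely infinite simple rings}, Proc. Amer. Math. Soc. \textbf{132} (2004), 2543--2547.
\bibitem{ABC} P.~Ara, M.~Brustenga, G.~Corti\~nas, \emph{$K$-theory of Leavitt path algebras}, M\"unster J. Math. \textbf{2} (2009), 5--33.
\bibitem{AGP} P.~Ara, K.~R.~Goodearl, E.~Pardo, \emph{$K_0$ of purely infinite simple regular rings}, $K$-Theory \textbf{26} (2002), 69--100.
\bibitem{Bo88} J.~Bourgain, \emph{Vector-valued Hausdorff--Young inequalities and applications}, in: Geometric aspects of functional analysis, Lecture Notes in Math. \textbf{1317}, Springer, 1988, 239--249.
\bibitem{CK} I.~Chatterji, M.~Kassabov, \emph{Examples of finitely presented groups with strong fixed point properties and property (T)}, arXiv:2601.22907.
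\bibitem{DJ} J.~Dymara, T.~Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. \textbf{150} (2002), 579--627.
\bibitem{EJ} M.~Ershov, A.~Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010), 303--347.
\bibitem{KR} M.~Kassabov, T.~R.~Riley, \emph{Diameters of Cayley graphs of $\SL_n(\ZZ/k\ZZ)$}, arXiv:math/0502221.
\bibitem{KM} S.~Krsti\'c, J.~McCool, \emph{Presenting $\GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra \textbf{141} (1999), 175--183.
\bibitem{La08} V.~Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. \textbf{143} (2008), 559--602.
\bibitem{La09} V.~Lafforgue, \emph{Propri\'et\'e (T) renforc\'ee banachique et transformation de Fourier rapide}, J. Topol. Anal. \textbf{1} (2009), 191--206.
\bibitem{LSW} J.~L\'ecureux, M.~de la Salle, S.~Witzel, \emph{Strong property (T), weak amenability and $\ell^p$-cohomology in $\tilde A_2$-buildings}, arXiv:2010.07043.
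\bibitem{Li14} B.~Liao, \emph{Strong Banach property (T) for simple algebraic groups of higher rank}, J. Topol. Anal. \textbf{6} (2014), 75--105.
\bibitem{Op17} I.~Oppenheim, \emph{Averaged projections, angles between groups and strengthening of Banach property (T)}, Math. Ann. \textbf{367} (2017), 623--666.
\bibitem{Pr} R.~Preusser, \emph{On general linear groups over exchange rings}, Linear Multilinear Algebra \textbf{70} (2022), 705--713.
\bibitem{dlS19} M.~de la Salle, \emph{Strong property (T) for higher rank lattices}, Acta Math. \textbf{223} (2019), 151--193.
\bibitem{Yao} J.~Yao, \emph{Strong Banach property (T) for $\SL_3(\mathbb{R})$}, arXiv:2611.30842.
\end{thebibliography}

\end{document}
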